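\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ts}{\mathbf X_g}
\newcommand{\moduli}{\mathcal M_g}
\newcommand{\teich}{\mathcal T_g}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\arcsinh}{\operatorname{arcsinh}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\begin{document}

{\Large\bfseries\scshape The Thurston set is disconnected in large genus}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\em Abstract.} The closed hyperbolic surfaces of genus $g$ whose systoles fill form a subset $\ts$ of moduli space, which Thurston proposed as a spine. We show that $\ts$ is disconnected for every sufficiently large $g$, and that its number of components tends to infinity with $g$. In particular it is not a retract of moduli space. On each of the components we construct, the length of the systole is almost constant.

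\section{Introduction}

The moduli space $\moduli$ of closed orientable surfaces of genus $g\ge2$ has no evident combinatorial model, and one would like hyperbolic geometry to supply one. The best known candidate is the {\it Thurston set} $\ts\subset\moduli$ of surfaces whose systoles {\it fill}, that is, whose shortest closed geodesics cut the surface into disks. Thurston \cite{Thurston} observed that systoles which do not fill can be lengthened simultaneously, and proposed that $\moduli$ deformation retracts onto $\ts$. Difficulties with his argument are discussed by Ji \cite{Ji} and Fortier Bourque \cite{FBdim}. Irmer \cite{Irmer,IrmerMS} has argued that the retraction does exist, while Gao and Wang \cite{GW} record the question as open.

Anderson, Parlier and Pettet \cite{APP} began the study of the shape of $\ts$, and pointed out that even its connectivity was unknown. Since then there has been progress on its metric position in $\moduli$ \cite{Gao}, on its dimension \cite{FBdim}, and on the number of systoles needed to fill \cite{FBfew,Mathieu}. It has also been computed in genus two \cite{ACIS} and along certain Teichm\"uller curves \cite{GW}. In this paper we settle the question of connectivity in large genus.

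\begin{theorem}\label{thm:main}
The number of connected components of $\ts$ tends to infinity with $g$. In particular, $\ts$ is disconnected for all sufficiently large $g$.
\end{theorem}

The preimage of $\ts$ in Teichm\"uller space $\teich$ is then disconnected too. So $\ts$ is not a retract of $\moduli$, and its preimage is not a retract of $\teich$, equivariantly or otherwise. This contradicts Thurston's proposal, and the assertion in \cite{Irmer} that the Thurston set is the image of a deformation retraction. It does not rule out a spine properly contained in $\ts$, and our proof gives no explicit bound on the genus.

We tell the components apart by the length of the systole. Theorem \ref{thm:main} follows by applying the next result to any finite number of values of $s$.

\begin{theorem}\label{thm:trap}
There is an unbounded set of numbers $s>0$ with the following property. For all sufficiently large $g$, depending on $s$, the set $\ts$ has a non-empty open and closed subset on which the length of the systole differs from $s$ by at most $\exp(-g^{1/6})$.
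\end{theorem}

The surfaces in question are glued from pieces of two kinds. Pieces of the first kind are rigid: their boundary has to be long if they are to contain no curve shorter than the systole. Pieces of the second kind carry systoles none of which can be spared if the systoles are to fill. These curves must therefore stay short, and this forces the boundary to be short. We arrange that the two constraints are barely compatible at one value of the systole and incompatible at the values on either side of it.

The rigid pieces come from an extremal problem of the type studied by Schmutz \cite{Schmutz} and Bavard \cite{Bavard}; explicit rigid surfaces were built by Fortier Bourque and Rafi \cite{FBR}. The other pieces are assembled from right-angled polygons along graphs of large girth, in the spirit of \cite{APP,FBfew,FBdim}. The way the two constraints are played against each other resembles prestress stability for tensegrities \cite{CW}.

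\section{Rigid surfaces with long boundary}\label{sec:rigid}

By a {\it bordered surface} we mean a compact oriented hyperbolic surface with geodesic boundary, and we call its boundary components {\it faces}. The lengths of the faces are allowed to vary in its Teichm\"uller space. We write $\ell_\gamma$ for the length function of a closed curve $\gamma$. For the collar lemma and hyperbolic trigonometry we refer to \cite{Buser}.

We use two standard tools. The first is the {\it strip deformation} along a simple orthogeodesic $\tau$ \cite{ThurstonStretch,DGK}. It shortens no closed geodesic, and the only faces it changes are those on which $\tau$ ends. Thus any face can be lengthened, keeping the others fixed, without shortening anything. If the waist of the strip is at $p\in\tau$, the derivative of $\ell_\gamma$ with respect to its width is \cite[Section 2.1]{DGK}
\begin{equation}\label{eq:strip}
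\sum_{x\in\gamma\cap\tau}\sin\angle_x(\gamma,\tau)\,\cosh d(x,p),
\end{equation}
with distances measured along $\tau$.

The second tool is the system of shear coordinates of an ideal triangulation spiralling to the faces. The lengths of the faces are linear in these coordinates. The following convexity is known \cite{BBFS,Theret,Gendulphe}; we include the short argument for the form we need.

\begin{lemma}\label{lem:convex}
If $\gamma$ is not peripheral, then $\ell_\gamma$ is an analytic function of the shears on the edges that $\gamma$ crosses, and its Hessian in these variables is positive definite.
\end{lemma}

\begin{proof}
The holonomy of $\gamma$ is a product of matrices $\mathrm{diag}(e^{x/2},e^{-x/2})$, one for each crossing, separated by the matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, both of which occur. So $\ell_\gamma/2$ is the pressure of $\sum\pm x/2$ on the mixing shift of sign sequences allowed by these matrices. Its Hessian in a direction $\xi$ is an asymptotic variance, which vanishes only if $\sum\pm\xi$ has the same average over all periodic allowed sequences. Both constant sequences are allowed, so that average is zero. One can pass from one constant sequence to the other, through allowed sequences, by changing one sign per period at a time. Hence $\xi$ vanishes on every edge crossed.
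\end{proof}

\subsection{An extremal one-holed torus}

Let $F$ be the fundamental group of a one-holed torus and let $F^{(k)}$ be its derived series, with $F^{(0)}=F$.

\begin{lemma}\label{lem:torus}
There is an absolute constant $c_0>0$ such that, for arbitrarily large values of $s$, there are $k\ge2$ and a one-holed torus $T$ with boundary length $\mu=e^{4-s/2}$ having the following properties.
\begin{enumerate}
\item[(a)] The shortest closed geodesics representing elements of $F^{(k)}$ have length $s$. Call this set of geodesics $A_0$.
\item[(b)] The differentials $\dd\ell_\alpha$, $\alpha\in A_0$, span the cotangent space at $T$, and
$\dd\ell_{\partial T}=\sum a_\alpha\,\dd\ell_\alpha$ with all $a_\alpha>0$. The number $D=\mu^{-1}\sum a_\alpha$ is at least $c_0$.
\item[(c)] The shortest orthogeodesic $\tau$ of $T$ has length $\eta\in[s-6,s-2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
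For $k\ge2$ let $\sys_k$ be the length of the shortest closed geodesic in $F^{(k)}$. Such a geodesic is neither peripheral nor a power of a simple curve. As $F^{(k)}$ is characteristic, $\sys_k$ is a function on moduli space. Let $\sigma(\mu)$ be its supremum over tori with boundary length $\mu\le1$.

Each such torus has an interior simple closed geodesic $\gamma$ of bounded length. A fixed word in the complementary pair of pants shows that $\sys_k\le C_k$ for some constant $C_k$. If $\gamma$ is shorter than a suitable $\varepsilon_k$, then every curve crossing $\gamma$ is longer than $C_k$, and lengthening $\gamma$ to $\varepsilon_k$ does not decrease $\sys_k$. So $\sigma(\mu)$ is a maximum over a compact set of Fenchel--Nielsen coordinates, and $\sigma$ is continuous and bounded.

Removing a disk around the cusp of a fixed punctured torus and uniformizing, we can obtain any boundary length, and by the Schwarz lemma no geodesic gets shorter. Since $\bigcap_kF^{(k)}$ is trivial, $\inf\sigma$ tends to infinity with $k$. For large $k$ we may therefore choose $\mu$ with
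\[
s:=\sigma(\mu)=2\log(1/\mu)+8 .
\]
Let $T$ realize $\sigma(\mu)$. This gives (a). The collar lemma and an area count give
$1/\sinh(\mu/2)\le\sinh(\eta/2)\le2\pi/\mu$. Hence $3/\mu\le e^{\eta/2}\le14/\mu$, which gives (c).

Suppose that $v\ne0$ is a tangent vector with $\dd\ell_{\partial T}(v)\le0$ and $\dd\ell_\alpha(v)\ge0$ for all $\alpha\in A_0$. Each $\alpha$ crosses all three edges of an ideal triangulation, as otherwise it would be a power of a simple curve. By Lemma \ref{lem:convex}, moving along the line through $v$ in shear coordinates strictly increases $\sys_k$, and it does not lengthen the boundary. Restoring the boundary length with a strip contradicts maximality. So there is no such $v$. Equivalently, the $\dd\ell_\alpha$ and $-\dd\ell_{\partial T}$ span, and satisfy a linear relation with positive coefficients. This is the first sentence of (b).

To bound $D$, we evaluate this relation on the strip deformation along $\tau$ with waist at its midpoint. The derivative of $\ell_{\partial T}$ is $2\cosh(\eta/2)\ge3/\mu$. We claim that the derivative of each $\ell_\alpha$ is $O(e^s)$, with an absolute constant. This will give $D\ge c\,\mu^{-2}e^{-s}=c\,e^{-8}$.

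In the universal cover, the closed $\eta/2$-neighborhoods of the boundary lines are convex and have disjoint interiors. Each lift of $\tau$ consists of two radial segments in two of them. Lift one period of $\alpha$, starting outside the interiors of these neighborhoods. By area it meets $O(s)$ of them, in intervals of lengths $\lambda_j$ with $\sum\lambda_j\le s$. The endpoints of the $j$th interval are joined along the frontier of the neighborhood by an arc of length at most $2\sinh(\lambda_j/2)$. The two families of radial segments recur along this frontier with period $\mu\cosh(\eta/2)\ge1$. So the interval contains $O(e^{\lambda_j/2})$ crossings, each within $\lambda_j/2$ of the waist. The sum \eqref{eq:strip} is thus $O(\sum e^{\lambda_j})=O(e^s)$.
\end{proof}

From now on we fix $s$, $k$, $T$ and $D$ as in the lemma, with $s$ larger than finitely many absolute constants which will appear below. Unless they are said to be absolute, constants may depend on these choices.

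\subsection{Passing to covers}

Given a surface $Z$ and a class $\phi\in H^1(Z;\Z)$, we write $Z_n$ for the cyclic cover defined by $\phi$ modulo $n$. Covers carry the lifted triangulation, and $\|\cdot\|$ is the Euclidean norm.

\begin{proposition}\label{prop:Z}
For every positive integer $d$ there are a finite cover $Z$ of $T$ of degree prime to $d$, a class $\phi\in H^1(Z;\Z)$, constants $\delta>0$ and $\kappa\ge1$, and an infinite set $\mathcal N$ of integers congruent to $1$ modulo $d$, in which ratios of consecutive elements tend to $1$, such that the following holds for $n\in\mathcal N$.
\begin{enumerate}
\item[(a)] The surfaces $Z$ and $Z_n$ have the same odd number $p\ge5$ of faces. All faces of $Z_n$ have the same length $L$, which is proportional to $n$.
\item[(b)] The closed geodesics of $Z_n$ of length at most $s+\delta$ are exactly the lifts of the curves of $A_0$, and these have length $s$.
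\item[(c)] The differentials of the lengths of the lifts of $A_0$ to $Z$ span the cotangent space. On $Z_n$, the linear map $J\xi=(\dd\ell_\alpha(\xi))_\alpha$ given by these lifts satisfies $\|\xi\|\le n^\kappa\|J\xi\|$.
\item[(d)] The faces are divided into ordered {\em groups}: one triple and $(p-3)/2$ pairs. Suppose $f,f'$ are adjacent in a group. Then every point of $f$ is within $\mu$ of the foot of a lift of $\tau$ leading to $f'$. The integers $\phi(f)$ and $\phi(f')$ are non-zero; modulo $d$, one of them is $0$ and the other is $\pm1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\rho$ so that every closed geodesic of $T$ of length at most $s+1$ is represented by a word of length at most $\rho$ in two generators of $F$. We build a tower of cyclic covers $T=T_0,T_1,\dots,T_{k-1}=Z$, regarded also as covers of a rose, such that:
\begin{enumerate}
\item[(i)] every element of $F^{(j)}$ lifts to a closed path at every vertex of $T_j$, and no other word of length at most $\rho$ has a closed lift;
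\item[(ii)] the differentials of the lengths of the lifts of $A_0$ span the cotangent space at $T_j$.
\end{enumerate}
Both statements hold for $j=0$. Assume them for some $j\le k-1$. The lifts of elements of $F^{(j+1)}$ are null-homologous in $T_j$. If a word of length at most $\rho$ lies in $F^{(j)}\setminus F^{(j+1)}$, then by (i) each of its lifts has the same self-intersections as its lift to the Cayley graph of $F/F^{(j)}$. These lifts are therefore homologically non-trivial. Choose $\phi_j\in H^1(T_j;\Z)$ not vanishing on any of these finitely many classes. Then (i) holds, with $j+1$ in place of $j$, for the cyclic cover defined by $\phi_j$ modulo any large integer.

As $A_0\subset F^{(j+1)}$, the curves of $A_0$ lift to closed curves in the infinite cyclic cover defined by $\phi_j$. The derivatives of their lengths with respect to the shears form a matrix $J(z)$ of Laurent polynomials. For the cover of degree $n$, the Fourier transform splits the Jacobian into the matrices $J(z)$ with $z^n=1$. By (ii), some maximal minor $\Delta(z)$ satisfies $\Delta(1)\ne0$. It has finitely many zeros, so (ii) holds for the cover of any large prime degree. For $j<k-1$ we let $T_{j+1}$ be such a cover, of degree larger than $d$.

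We impose a few further conditions on the $\phi_j$. We ask that $\phi_0$ be non-zero on the non-separating loop formed by $\tau$ and a boundary arc. If $p\ge5$ is the degree of $T_1$, then $T_1$ has $p$ faces of length $\mu$, which the lifts of $\tau$ join in a cycle. We cut this cycle into one triple and some pairs. For $j\ge1$ we ask that $\phi_j$ be non-zero on every face, so that each face has connected preimage in the next cover. This gives the first assertion of (d).

For the last class $\phi=\phi_{k-1}$ we also prescribe residues. Label the faces alternately $0$ and $1$ along each group, choosing the labels on the triple so that the number of $1$s is even, and change half of the $1$s to $-1$. The labels sum to zero, so they are the values on the faces of some class $\phi'$. The coset $\phi'+dH^1(Z;\Z)$ is not covered by finitely many hyperplanes, so we can choose $\phi$ in it.

Finally let $M$ be a common multiple of $d$, of the numbers $\phi(f)$, and of the orders of the roots of unity that are zeros of the last minor $\Delta$. For small $c>0$, let $\mathcal N$ consist of the large $n\equiv1\pmod M$ such that $|z^n-1|\ge c$ for every zero $z$ of $\Delta$ on the unit circle. By equidistribution of irrational rotations, $\mathcal N$ meets $[x,(1+\varepsilon)x]$ for every $\varepsilon>0$ and all large $x$. For $n\in\mathcal N$, these zeros are at distance at least $c/n$ from all $n$th roots of unity. At the $n$th roots of unity, $|\Delta|$ is therefore at least a fixed negative power of $n$, and so is the least singular value of $J(z)$. This proves (c). Statement (a) holds as $n$ is prime to each $\phi(f)$, and (b) follows from (i) for $j=k$.
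\end{proof}

\section{Right-angled surfaces with prescribed boundary}\label{sec:right}

Our second kind of piece has a boundary which is as long as its systoles permit. We need to prescribe the length of this boundary very accurately, and also the rate at which it grows with the systole.

\subsection{Strips}

Call a length {\it admissible} if it equals $s/m$ for an even integer $m$. In a fixed compact range, consecutive admissible lengths differ by $O(1/s)$. A {\it pattern} of period $N$ is an $N$-periodic sequence of admissible lengths $u_i=s/m_i$, together with $N$-periodic {\it weights} $b_i>1$ such that
\begin{equation}\label{eq:weights}
u_i=\Phi_i(b):=\arcsinh\frac{b_{i-1}}{\sqrt{b_i^2-1}}+\arcsinh\frac{b_{i+1}}{\sqrt{b_i^2-1}} .
\end{equation}
This has a geometric meaning. Write $b_i=\cosh w_i$. On one side of a geodesic, the {\it axis}, draw lines at distances $w_i$ from it, with consecutive feet at distances $\delta_i$ given by $\cosh\delta_i=\coth w_i\coth w_{i+1}$. By the formulas for right-angled pentagons, consecutive lines meet orthogonally and cut out a convex chain with sides $u_i$. The region between the axis and the chain is the {\it strip} of the pattern. We define the {\it length} and the {\it slope} of the pattern by
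\[
\ell(u)=\sum_{i=1}^N\delta_i,\qquad E(u)=\frac1{s\,\ell(u)}\sum_{i=1}^Nb_iu_i .
\]
The length is the translation length of a product of translations along the sides and rotations at the corners. The usual first variation formula gives $\partial\ell/\partial u_i=\cosh w_i=b_i$.

\begin{lemma}\label{lem:pattern}
There are a finite set of admissible lengths, all at most $s/20$, and a number $H$ with the following property. Given $E\in[D/2,2D]$ and $\varepsilon>0$, there are $0<\nu_1<\nu_2$ such that, for all large $\lambda$ and all integers $N\in[\nu_1\lambda,\nu_2\lambda]$, there is a pattern of period $N$ with sides in this set for which
\begin{enumerate}
\item[(a)] $1.03\le b_0\le1.07$, and $98\le b_i\le H$ for $i\not\equiv0\pmod N$;
\item[(b)] $|E(u)-E|<\varepsilon$;
\item[(c)] $\lambda<\ell(u)<\lambda+\exp(-\lambda^{1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a way to solve \eqref{eq:weights}. The function $\Phi_i$ increases with $b_{i\pm1}$, decreases with $b_i$, and strictly decreases when $b$ is multiplied by a number larger than $1$. Suppose that a periodic profile $b$ solves \eqref{eq:weights} exactly, except at indices where $(b_{i-1},b_i,b_{i+1})$ lies in a fixed compact set and the error is $O(1/s)$. Here the set and the constant are absolute. As $s$ is large,
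\[
\Phi_i(1.01\,b)\le u_i\le\Phi_i(0.99\,b)\quad\text{for all } i .
\]
Solving the $i$th equation for $b_i$ defines a monotone map, and iterating it gives an exact solution between $0.99\,b$ and $1.01\,b$.

We apply this to arbitrary concatenations of the following blocks.
\begin{itemize}
\item A {\it background} side has profile $100$, and is an admissible length within $O(1/s)$ of the value given by \eqref{eq:weights}. A {\it defect} has the same profile and the next admissible length.
\item The {\it gate block} has profile $100,\,1.05,\,100$, with sides rounded to admissible lengths. It is used once, with its middle at $i=0$.
\item A {\it hump} follows the target $100,100,200,400,\dots,2^h\cdot100,\dots,200,100,100$. Given $b_{i-1}$ and $b_i$ close to their targets, we can choose $u_i$ admissible so that the number $b_{i+1}$ determined by \eqref{eq:weights} is within a factor $1+O(1/s)$ of its target. So the equations hold exactly, except near the two ends, where we reset the profile to $100$.
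\end{itemize}
All sides are bounded by an absolute constant, and (a) holds for every concatenation. The background alone has slope $O(1/s)$, which is less than $c_0/2\le D/2$. The pattern made of humps alone has bounded length, so its slope tends to infinity with $h$. We fix $h$ so that this slope exceeds $2D$, and this determines $H$.

The weights depend locally on the sides. Indeed, suppose that two concatenations agree at all indices within $Q$ of $i$, and superimpose their chains there. Both axes stay at bounded distance from the common part, so they are $O(e^{-cQ})$-close in the middle. The two values of $b_i$ therefore differ by $O(e^{-cQ})$.

Consider now a pattern consisting of the gate block, a run of humps, a run of background sides and a run of $j$ defects. By locality, its length and the sum $\sum b_iu_i$ are linear functions of the sizes of the three runs, up to $O(1)$. We choose the number of humps, proportional to $\lambda$, so that a pattern of length $\lambda$ without defects has slope tending to $E$. If $j\le\varepsilon'\lambda$ with $\varepsilon'$ small, then (b) holds. Turning a background side into a defect changes the length by an amount bounded above and away from zero, always of the same sign. So for all $N$ in an interval $[\nu_1\lambda,\nu_2\lambda]$, the length passes through $\lambda$ in bounded steps as $j$ varies.

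It remains to achieve the accuracy in (c). Let $Q=\lfloor\lambda^{1/3}\rfloor$, and reserve $CQ$ {\it slots} of $3Q+2$ sides in the background run, where $C$ is a large constant. A slot holds two defects separated by $r\in[1,Q]$ background sides, with at least $Q$ background sides before and after. The slots use $O(\lambda^{2/3})$ sides, so they do not affect the previous paragraph.

Let $P\in\mathrm{SL}_2(\R)$ move along a background side and turn the corner. In a suitable basis $P=\mathrm{diag}(\rho,\rho^{-1})$ with $\rho>1$. The matrix $P'=(p_{ij})$ of a defect is obtained from $P$ by a small translation along the line of the side. That line is at positive distance from the axis, so $P'$ fixes neither endpoint of the axis, and $p_{12}p_{21}\ne0$. In an infinite background, the contribution of a slot to the length is
\[
2\log\big|\rho^{-r}(P'P^rP')_{11}\big|+\text{const}=v_r+\text{const},\qquad
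v_r=2\log\Big(1+\frac{p_{12}p_{21}}{p_{11}^2}\rho^{-2r}\Big).
\]
By locality the contributions of the slots add, with total error $O(\lambda e^{-cQ})$. The numbers $v_r$ have the same sign, the ratios $v_r/v_{r+1}$ are bounded, and $v_Q=O(e^{-cQ})$. Start with $r=Q$ in every slot, and choose $j$ so that $\lambda+\frac12\exp(-\lambda^{1/4})-\ell(u)$ is bounded and has the sign of the $v_r$. Expanding this number greedily in $v_1,v_2,\dots$ uses each $v_r$ a bounded number of times, so there are enough slots. The final error is $O(\lambda e^{-cQ})$, which proves (c).
\end{proof}

\subsection{Assembling the strips}

\begin{proposition}\label{prop:R}
There are a multiple $d$ of $72$ and $\delta>0$ with the following property. For every pattern given by Lemma \ref{lem:pattern} with $N$ large, and for $r\in\{2,3\}$, there is a connected bordered surface $R$ with $\chi(R)=-dN/4$, carrying a family $B$ of simple closed geodesics of length $s$, such that:
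\begin{enumerate}
\item[(a)] The curves of $B$ form a four-valent graph with right angles. It cuts $R$ into $2r$ annuli, each of which is the quotient of the strip by $d/2r$ periods. All edges of a curve $\beta\in B$ are sides of the same type $i\in\Z/N\Z$, and we write $b_\beta=b_i$.
\item[(b)] There are $r$ black and $r$ white faces, and every edge separates a black annulus from a white one. Each black annulus meets each white annulus along some {\em gate}, meaning an edge of type $0$.
\item[(c)] Every closed geodesic not in $B$ has length greater than $s+\delta$.
\item[(d)] On the Teichm\"uller space of $R$, at the point $R$, we have
\[
\dd\ell_{\partial R}=\sum_{\beta\in B}2b_\beta\,\dd\ell_\beta,\qquad \sum_{\beta\in B}2b_\beta=E(u)\,\ell_{\partial R},
\]
where $\ell_{\partial R}$ is the total length of the faces.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be a graph with levels indexed by $\Z/N\Z$. Level $i$ has $d/2m_i$ vertices, each with $m_i/2$ edges going to each of the levels $i\pm1$. For each vertex take an annulus around a curve of length $s$, with $m_i$ equally spaced marked points assigned alternately to edges going up and down. Plumb these annuli along the edges of $Y$, respecting orientations. A boundary component of the result runs monotonically through the levels. We call it black if its boundary orientation goes up, and white otherwise. Attaching a quotient of the strip to each boundary component gives a bordered surface $R$ with $dN/4$ crossings, in which the two sides of each edge are mirror images and have opposite colors. We must choose $Y$ and the plumbing so as to control the short curves and the faces.

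{\it Short curves.} Since the weights are bounded, there is $K\ge10$, independent of the pattern, such that every closed geodesic of length at most $s+1$ projects to a closed walk in $Y$ with at most $K$ edges. Suppose that $Y$ has girth greater than $K$. Such a geodesic then lifts to the cover $R_\infty$ corresponding to the universal cover of $Y$, whose fundamental group is normally generated by the curves of $B$. This cover is tiled by copies of the strip, permuted simply transitively by the Coxeter group with generators $t_i$, $i\in\Z$, and relations
\[
t_i^2=(t_it_{i+1})^2=(t_{i-1}t_{i+1})^{m_i/2}=1 .
\]
Let $\gamma$ be a shortest closed geodesic of $R_\infty$. The tiles are simply connected, so $\gamma$ crosses the fixed set of some reflection $t$. This set separates, so $\gamma$ has an arc $\gamma_1$ of at most half its length with both ends on it. The closed curve $\gamma_1\cup t\gamma_1$ is essential and no longer than $\gamma$. It is therefore a geodesic, and equals $\gamma$. Thus $\gamma$ is orthogonal to every wall it crosses, and runs along the common perpendicular of two sides $i,j$ of a tile. As it closes up, $t_it_j$ has finite order. So $|i-j|=2$ and $\gamma$ is a lift of a curve of $B$. Hence all other closed geodesics of $R_\infty$ are longer than $s$. A length not exceeding $s+1$ depends only on a bounded word in boundedly many consecutive sides, so only finitely many such lengths occur. This gives a uniform $\delta$ in (c).

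{\it Girth.} By a {\it switch} we mean exchanging the upper endpoints of two edges of $Y$ joining the same two levels. We argue as Erd\H os and Sachs do \cite{ES}. Let $d_0$ be a large common multiple of all possible $2m_i$, and take any graph as above with $d_0$ in place of $d$. If its girth is $g_0\le K$, switch an edge on a shortest cycle with an edge at distance more than $K$ from it. Such an edge exists as the degrees are bounded and $d_0$ is large. Each new cycle has length greater than $K$ or at least $2g_0$. Repeating this, we reach a graph $Y_0$ of girth greater than $K$.

Let $d=72d_0$, and start from $72$ disjoint copies of one plumbing on $Y_0$. We allow further switches between edges in different copies, at levels more than $K$ apart. These keep the girth greater than $K$, since a short cycle through the two new edges of a switch would contain a path in one copy joining the ends of a deleted edge.

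{\it Faces.} Cut the boundary components at their sides of type $0$. This gives a set $\Omega$ of $d$ {\it strands}, half of each color. Following the boundary upwards defines a color-preserving permutation $\theta$ of $\Omega$, whose cycles are the faces. It is even on each color, since the number of copies is even.

Four strands pass through each crossing, two of each color. A switch composes $\theta$ with an involution exchanging two such sets of four. Plumbing the new crossings suitably, we can make it exchange any given strands of the same color in these sets. Several switches compose $\theta$ with the product of their involutions, in the order of their levels.

Let $\Pi_i$ be the set of involutions obtained from allowed switches between levels $i$ and $i+1$. Take strands $x,y,z$ of the same color in three different copies. Choose $\pi\in\Pi_i$ with $\pi x=y$ and $\pi'\in\Pi_{i+2}$ with $\pi'x=z$. The two crossings on $x$ have no other strand in common, by the girth of $Y_0$ and because the two sides of an edge turn in opposite directions at its end. So the supports of $\pi$ and $\pi'$ meet only in $x$, and their commutator is a $3$-cycle on $\{x,y,z\}$. These $3$-cycles generate the product of the two alternating groups.

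There are only finitely many possibilities for $(\Pi_i,\Pi_{i+2})$. When $N$ is large, one of them recurs at as many widely separated levels as we wish. We can therefore compose $\theta$ with any permutation that is even on each color. Moreover, turning one annulus through $\pi$ at a single crossing leaves $Y$ unchanged and transposes two black and two white strands. So $\theta$ can be any color-preserving permutation having the same parity on the two colors.

The gates match the black strands with the white ones. Divide the $d/2$ gates into $r^2$ classes of equal size, arranged in an $r\times r$ table. Choose $\theta$ so that its black cycles are the rows and its white cycles are the columns. This gives (a) and (b), and $R$ is connected.

{\it The derivative.} Near $R$, the lengths of the faces are functions of the edge lengths and angles of the geodesic graph $B$. Lengthening an edge of type $i$ lengthens each of the two adjacent faces at rate $b_i$. Changing an angle affects four congruent corners, two with each sign, and does not change the total length to first order. This gives the first formula in (d). The second holds since $\sum2b_\beta=d\sum_ib_i/m_i$ and $\ell_{\partial R}=d\,\ell(u)$.
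\end{proof}

\section{$\ts$ is disconnected}\label{sec:proof}

We can now prove the following.

{\bf Theorem \ref{thm:trap}.} {\em There is an unbounded set of numbers $s>0$ with the following property. For all sufficiently large $g$, depending on $s$, the set $\ts$ has a non-empty open and closed subset on which the length of the systole differs from $s$ by at most $\exp(-g^{1/6})$.}

\subsection{Gluing the pieces}

We take $d$ from Proposition \ref{prop:R} and apply Proposition \ref{prop:Z} with this $d$. Let $\delta\le1$ work in both. Constants below do not depend on $n$, and $o(1)$ refers to $n\to\infty$ in $\mathcal N$.

We first choose a slope for each group $G$ of faces. Let $c=(c_G)$ be a vector of real numbers. By Proposition \ref{prop:Z}(c) we can solve
\begin{equation}\label{eq:stress}
\sum_Gc_G\sum_{f\in G}\dd\ell_f=\sum_\alpha a_\alpha(c)\,\dd\ell_\alpha
\end{equation}
on $Z$, with $\alpha$ ranging over the lifts of $A_0$. We take $a(c)$ linear in $c$, and equal at $c=(1,\dots,1)$ to the lift of the positive solution in Lemma \ref{lem:torus}. Equation \eqref{eq:stress} lifts to $Z_n$. There $\sum_\alpha a_\alpha(c)=L\sum_Gc_G|G|D_G$, for constants $D_G$ with $\sum|G|D_G=pD$.

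As there are at least two groups, we can choose $E_G\in[D/2,2D]$, not all equal to $D_G$, with $\sum|G|E_G=pD$. The linear form
\[
\Lambda(c)=\sum_Gc_G|G|(E_G-D_G)
\]
is then non-zero and vanishes at $(1,\dots,1)$. So there are positive vectors $c^+$ and $c^-$ with
\[
\Lambda(c^+)>0>\Lambda(c^-),\qquad a_\alpha(c^\pm)>0\ \text{ for all }\alpha .
\]
Fix $\varepsilon>0$ so that these signs persist, with a definite margin, when each $E_G$ moves by at most $\varepsilon$.

Let $1\le q\le d$ and $n\in\mathcal N$. Take $2q$ copies of $Z_n$, indexed modulo $2q$. For each group $G$ take $q$ surfaces $R$ from Proposition \ref{prop:R}, with $r=|G|$, using patterns from Lemma \ref{lem:pattern} with $E=E_G$ and $\lambda=2rL/d$. Their faces are longer than $L$, by at most
\[
\epsilon_n=O(e^{-c\,n^{1/4}}).
\]
We attach each $R$ to the faces in $G$ of two copies of $Z_n$. For the triple we use copies $2i-1$ and $2i$, and for the pairs we use copies $2i$ and $2i+1$. Along the group the colors alternate, starting with black in one copy and white in the other. Topologically this gives a closed, connected, oriented surface. Its genus satisfies
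\[
g-1=q\,n\deg(Z\to T)+\frac d8\sum_RN_R ,
\]
where $N_R$ is the period of the pattern of $R$.

Every large $g$ arises in this way, with $n$ comparable to $g$. Indeed, $n\equiv1\pmod d$ and the degree of $Z$ is prime to $d$, so we can choose $q$ to give the right residue modulo $d$. The sum $\sum N_R$ then takes every integer value in an interval $[\nu n,\nu'n]$, with $\nu<\nu'$ independent of $n$. Ratios of consecutive elements of $\mathcal N$ tend to $1$, so no large $g$ is missed.

We call the hyperbolic structures constructed on the pieces the {\it models}. We write $A$ for the set of all lifts of $A_0$ to the copies of $Z_n$, and $B$ for the union of the families $B$. Triangulate each $R$ dually to the trivalent graph obtained by splitting every crossing. Each edge of this triangulation is crossed by a curve of $B$.

For $y\in\teich$, let $\xi=(\xi_Z,\xi_R)$ be the difference between the shear coordinates of the pieces of $y$ and those of the models. Define the open set
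\[
U=\{y\in\teich:\ \|\xi\|<n^{-\kappa-3}\}.
\]
The twists along the faces are unrestricted, so $\overline U$ is compact modulo Dehn twists.

The right-angled hexagons dual to the triangulations of the models have sides bounded above and below, independently of $n$. These sides are uniformly Lipschitz functions of the shears, as the endpoints of the lifted faces are given by geometrically convergent series in them. So for $y\in\overline U$ each piece is $(1+O(n^{-4}))$-bi-Lipschitz to its model. The faces have length $O(n)$, so positions along them are distorted by $o(1)$.

\subsection{The curves of $B$ cannot be spared}

A {\it bridge} is a closed geodesic made of two arcs. The first lies in a copy of $Z_n$ and joins two faces that are adjacent in a group. The second lies in the piece $R$ attached to these faces, and meets $B$ exactly once, in a gate.

\begin{lemma}\label{lem:short}
For large $n$ and $y\in\overline U$, every closed geodesic of length at most $s+\delta/2$ belongs to $A\cup B$ or is a bridge. All bridges of at most this length through a given pair of faces use the same gate.
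\end{lemma}

\begin{proof}
For geodesics contained in a piece, this follows from Propositions \ref{prop:Z}(b) and \ref{prop:R}(c). Any other geodesic alternates between arcs in the two kinds of pieces. By Lemma \ref{lem:torus}(c), an arc in $Z_n$ has length at least $s-7$. So there is just one, and the arc in $R$ has length at most $8$.

An edge of type $i$ is at distance at least $w_i-o(1)$ from all faces, and $w_i>5$ for $i\ne0$. So the arc in $R$ crosses only gates. It crosses at least one, and it cannot cross two in succession, since the gates of a strip are a whole period apart. It therefore joins a black face to a white one, both attached to the same copy of $Z_n$. These faces $f,f'$ are adjacent in their group, so the geodesic is a bridge.

Parametrize $f$ and $f'$ by arc length $x,x'\in\R/L\Z$ in the model of $Z_n$. Lift a fixed smooth map $Z\to\R/\Z$ representing $\phi$, and rescale it to a map $Z_n\to\R/L\Z$. This map is Lipschitz, uniformly in $n$, and on $f$ it equals $\phi(f)x+\mathrm{const}+O(1)$. The endpoints of the arc in $Z_n$ thus satisfy
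\begin{equation}\label{eq:align}
\phi(f)\,x-\phi(f')\,x'=\mathrm{const}+O(1)\pmod L .
\end{equation}
They are also within $O(1)$ of the feet of the gate. Along each face, the feet of the gates are spaced $L/d'+o(1)$ apart, where $d'=d/2r$.

Suppose that the gates of two bridges differ by $j$ steps along $f$ and $j'$ steps along $f'$. For large $n$, \eqref{eq:align} gives $\phi(f)j\equiv\phi(f')j'\pmod{d'}$. By Proposition \ref{prop:Z}(d), one of $j,j'$ vanishes modulo $d'$, so the gates are the same.
\end{proof}

\begin{lemma}\label{lem:essential}
If $y\in\overline U$ and the systoles of $y$ fill, then every curve of $B$ is a systole.
\end{lemma}

\begin{proof}
The curves of $B$ have length $s+o(1)$, so Lemma \ref{lem:short} applies to all systoles. In a given piece $R$, the systoles not in $B$ thus meet $B$ in at most four gates. Remove these gates from the inner boundaries of the at most six annuli of $R$. What remains has at most $14$ components.

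Let $\beta\in B$ lie in $R$. It has at least $20$ edges, and at least $16$ of them remain. Each joins two of the $14$ components, so some of them form a cycle. Running close alongside the components in this cycle, we obtain a simple closed curve $\gamma$. It crosses some edges of $\beta$, once each, and misses all other curves of $B$ and all systoles other than $\beta$.

If $\beta$ is not a systole, then $\gamma$ lies in a complementary region of the systoles, and so bounds a disk. No other curve of $B$ meets this disk, so it contains no crossing. An arc of $\beta$ in the disk therefore lies in a single edge. That edge meets $\gamma$ twice, a contradiction.
\end{proof}

\subsection{The systole is trapped}

\begin{lemma}\label{lem:trap}
Let $n$ be large and $y\in\overline U$. Suppose that $\ell_\beta(y)\le s'\le\ell_\alpha(y)$ for all $\beta\in B$ and $\alpha\in A$. Then $\|\xi\|$ and $|s'-s|$ are at most $\exp(-n^{1/5})$. In particular $y\in U$.
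\end{lemma}

\begin{proof}
Let $c$ be one of $c^\pm$. Write $a_\alpha=a_\alpha(c)$, and put $\hat b_\beta=2c_Gb_\beta$ when $\beta$ lies in a piece attached to the group $G$. These numbers are bounded above and away from zero. We estimate
\[
W=\sum_fc_{G(f)}\,(\ell_f(y)-L),
\]
a sum over all the gluing curves, from both sides. Recall that lengths of faces are linear in the shears.

Each curve of $A\cup B$ crosses boundedly many edges, each edge is crossed by boundedly many of these curves, and the shears lie in a fixed compact set. So Taylor's formula and \eqref{eq:stress} give
\[
W=\sum_Aa_\alpha\,\dd\ell_\alpha(\xi)\ \ge\ \sum_Aa_\alpha(\ell_\alpha(y)-s)-C\|\xi_Z\|^2 .
\]
On the other side, Proposition \ref{prop:R}(d) and Lemma \ref{lem:convex} give, for some $c_1>0$,
\[
W\le C\epsilon_n+\sum_B\hat b_\beta\,\dd\ell_\beta(\xi)\ \le\ C\epsilon_n+\sum_B\hat b_\beta(\ell_\beta(y)-s)-c_1\|\xi_R\|^2 .
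\]
Combining these and using $\ell_\beta(y)\le s'$, we obtain
\[
\sum_Aa_\alpha(\ell_\alpha(y)-s')+c_1\|\xi_R\|^2+\Big(\sum_Aa_\alpha-\sum_B\hat b_\beta\Big)(s'-s)\le C(\epsilon_n+\|\xi_Z\|^2).
\]
By Proposition \ref{prop:R}(d), $\sum\hat b_\beta-\sum a_\alpha$ equals $2qL\Lambda(c)$, up to the errors allowed for in the choice of $\varepsilon$. For one of the two choices of $c$, the third term is therefore at least a constant multiple of $n|s'-s|$. All three terms are then non-negative, and
\begin{equation}\label{eq:trap}
\sum_A(\ell_\alpha(y)-s')+\|\xi_R\|^2+n|s'-s|\le C(\epsilon_n+\|\xi_Z\|^2).
\end{equation}
Since $A$ has $O(n)$ elements, $\sum_A|\ell_\alpha(y)-s|$ satisfies a bound of the same form. Taylor's formula and Proposition \ref{prop:Z}(c) now give
\[
\|\xi_Z\|\le n^\kappa\|J\xi_Z\|\le Cn^\kappa(\epsilon_n+\|\xi_Z\|^2).
\]
As $\|\xi_Z\|\le n^{-\kappa-3}$, the last term can be absorbed, and $\|\xi_Z\|\le Cn^\kappa\epsilon_n$. Substituting this in \eqref{eq:trap} proves the lemma.
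\end{proof}

Our last step is to find a surface of the Thurston set in $U$.

\begin{lemma}\label{lem:exists}
For large $n$ there is a point of $U$ whose systoles fill.
\end{lemma}

\begin{proof}
Give each $R$ its model structure. In each copy of $Z_n$, lengthen the faces to match, by lifting strip deformations of $Z$. The lengths change by at most $\epsilon_n$, so any gluing gives a point of $U$. At this point the curves of $B$ have length $s$ and those of $A$ have length at least $s$. Call a curve of $A$ {\it tight} if its length is exactly $s$.

Suppose that some non-peripheral simple closed geodesic in a copy of $Z_n$ is crossed by no tight curve, and twist along it. This preserves the lengths of the faces and of the tight curves. By Lemma \ref{lem:trap} with $s'=s$, we cannot leave $U$ while all curves of $A$ have length at least $s$. But the twist path is unbounded in the Teichm\"uller space of the piece. So at some first time a new curve becomes tight. After finitely many such steps, the tight curves cut each copy of $Z_n$ into disks and peripheral annuli.

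We now choose the twists along the faces. In each group of each copy, fix any twist on the second face $f'$, and let $f$ be another face of the group. We vary the twist along $f$.

Since $\phi(f)\ne0$, each gate satisfies \eqref{eq:align} only for a set of twists of bounded measure in $\R/L\Z$. There are boundedly many gates. So for some twist, every closed geodesic crossing $f$ is longer than $s+\delta/2$.

On the other hand, take a gate between $f$ and $f'$. The orthogeodesic through it has length $2w_0<3/4$. By Proposition \ref{prop:Z}(d), its foot on $f'$ is within $\mu+o(1)$ of a lift of $\tau$ leading to $f$. Twisting along $f$ to bring the other two feet together, we get a closed curve that crosses $f$ once and has length at most $\eta+3/4+\mu+o(1)<s$.

By continuity, for some twist the shortest closed geodesic crossing $f$ has length exactly $s$. By Lemma \ref{lem:short} it is a bridge through $f$ and $f'$, and the choices for different faces $f$ do not interfere with each other.

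The resulting surface has systole $s$. The curves of $B$ and the tight curves cut it into disks and one annulus around each gluing curve. Each of these annuli is crossed by a bridge of length $s$. Hence the systoles fill.
\end{proof}

We can now finish. Let $\widetilde{\mathbf X}_g\subset\teich$ be the preimage of $\ts$. It is closed, because the systoles of a surface include those of all nearby surfaces. If $y\in\widetilde{\mathbf X}_g\cap\overline U$, then by Lemma \ref{lem:essential} we may apply Lemma \ref{lem:trap} with $s'$ the systole of $y$. So
\[
\widetilde{\mathbf X}_g\cap\overline U=\widetilde{\mathbf X}_g\cap U ,
\]
and on this set the systole is within $\exp(-n^{1/5})$ of $s$. Its image in $\ts$ is open because $U$ is open, and compact because $\overline U$ is compact modulo Dehn twists. It is non-empty by Lemma \ref{lem:exists}. As $n$ is comparable to $g$, and Lemma \ref{lem:torus} provides arbitrarily large values of $s$, this proves Theorem \ref{thm:trap}, and with it Theorem \ref{thm:main}. \qed

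\end{document}
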